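\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\inorm}[1]{\left\|#1\right\|_\infty}

\title{Star Preconditioning for Faster Parallel Stable Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm that finds a stable matching in $\tO(m^{1/3})$ depth and polynomial work, where $m$ is the number of acceptable pairs. To our knowledge, the best previous bound was $\tO(m^{1/2})$ (Feder--Megiddo--Plotkin, 1994). For $n$ agents with complete preference lists, this lowers the depth from $\tO(n)$ to $\tO(n^{2/3})$. The algorithm also describes the whole lattice of stable matchings, and it gives the same bound for stable roommates, lexicographically first maximal matching, and the evaluation of comparator circuits.

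We use the star preconditioning method developed for unit-capacity minimum cost flow (Axiotis--M\k{a}dry--Vladu, 2020). Attaching a star to a network of comparators bounds the potentials that arise in an interior point method, and this lets us simulate $h$ rounds of deferred acceptance in $\tO(\sqrt h)$ depth. The star leaves behind $\tO(m/h)$ defects. We remove each of them in polylogarithmic depth by maintaining an ordered decomposition of the network into cycles.
\end{abstract}

\section{Introduction}

Pairing up agents so that no two of them would rather leave their partners for each other is one of the basic tasks of market design. In the bipartite case such a \emph{stable matching} always exists, and the deferred acceptance algorithm of Gale and Shapley~\cite{GS62} finds one in time linear in the number $m$ of acceptable pairs. The parallel complexity of the problem is much less understood. Proposals can trigger one another in a chain of length $\Omega(m)$, and the existence of a fast parallel algorithm already appears among the open problems of Gusfield and Irving~\cite{GI89}. Stable matching is complete for the class $\mathsf{CC}$ of problems that reduce to evaluating comparator circuits~\cite{MS92,Sub94}, and this class is conjectured not to lie in $\NC$~\cite{CFL14}. It is therefore natural to ask how large a polynomial speedup is possible. In 1994, Feder, Megiddo and Plotkin~\cite{FMP00} obtained depth $\tO(\sqrt m)$ with an interior point method. We know of no improvement since then. In particular, we know of no algorithm of depth $o(n)$ and polynomial work for $n$ agents with complete lists.

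\subsection{Our Contributions}

We show that a stable matching can be computed deterministically in $\tO(m^{1/3})$ depth and polynomial work (Theorem~\ref{thm:main}). With complete lists the depth is $\tO(n^{2/3})$. The same bound holds for stable roommates, for lexicographically first maximal matching, and for comparator circuits with $m$ gates. We also evaluate comparator circuits of depth $h$ in depth $\tO(\sqrt h)$, whatever their width (Section~\ref{sec:extensions}). These results do not decide whether stable matching is in $\NC$, and our work bound is a polynomial that we have not tried to optimize.

The plan of the algorithm comes from the minimum cost flow algorithm of Axiotis, M\k{a}dry and Vladu~\cite{AMV20}. They add a star to the graph, which keeps the potentials of each Newton step small in $\ell_\infty$ norm and so allows longer steps. The star also corrupts the solution, but only by a few units of flow, which are then repaired one at a time. Balancing the number of steps against the number of repairs gives the exponent $1/3$. We carry out both halves of this plan for stable matching.

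For the first half, we view deferred acceptance as the motion of tokens through a network of comparators. We join every arc of the network to a hub with weight $1/h$. The resulting complementarity problem has a unique solution, which records the first $h$ rounds of the token process. Our preconditioning lemma shows that its central path can be followed in $\tO(\sqrt h)$ steps, with only a logarithmic dependence on the size of the network. For flows, the star must be supplemented by an $\ell_p$ regularizer and by changes to the barrier weights. Here it suffices on its own, because the same potentials control both variables of each complementary pair. Every step thus reduces to linear algebra, which is in $\NC$.

The second half needs a different tool. The repairs in~\cite{AMV20} are sequential shortest path computations. In our setting even one misplaced token may have a long walk ahead of it, along which it keeps meeting its own earlier steps. We handle this by computing more than a single matching: we maintain an ordered partition of the entire network into cycles, which we call a \emph{layering}. We show that after two arcs are rewired, a layering can be updated in $\NC$. The interior point method is used to cut the network into two independent parts of comparable size, after rewiring a few arcs. We layer the parts recursively and then undo the rewiring.

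\subsection{Previous Work}

We discuss only the results closest to ours, and refer to~\cite{GI89} for stable matching and to~\cite{GHR95} for parallel complexity.

Mayr and Subramanian~\cite{MS92}, Subramanian~\cite{Sub94} and Feder~\cite{Fed92} expressed stable matchings as stable configurations of Boolean networks with feedback. Our network is theirs, closed up by a sorting network. For acyclic comparator circuits, a combinatorial algorithm of depth $\tO(\sqrt m)$ is known~\cite{MS92,GHR95}. Feder, Megiddo and Plotkin~\cite{FMP00} reached the same bound for stable matching, where feedback is present, by running $\tO(\sqrt m)$ iterations of a path-following method. Almost stable matchings can be found much faster by stopping deferred acceptance early~\cite{FKPS10}. We use the same kind of counting argument to bound the number of tokens that are still moving.

The use of preconditioning edges and a combinatorial repair phase to go below $\sqrt m$ interior point iterations originates with M\k{a}dry~\cite{Mad13}, and was developed further in~\cite{CMSV17,AMV20,LS20}. We also borrow from Liu and Sidford~\cite{LS20}, by way of~\cite{AMV20}, the idea of modifying the barrier outside a small box and then proving that the next central point lies inside the box. Vladu~\cite{Vla25} obtained $\tO(n^{1/3})$ iterations for some problems involving symmetric M-matrices. Square-root bounds have recently been improved for parallel and streaming reachability as well~\cite{ABPS26,HLMT26}. Reachability is in $\NC$, so the difficulty there lies in limiting work or space.

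Our combinatorial tools have familiar sources. Layerings generalize the rotations of Irving and Leather~\cite{IL86}, and they are built by cycle popping and loop erasure, as in Wilson's algorithm~\cite{Wil96}. Lexicographic depth-first search in acyclic digraphs is known to be in $\NC$~\cite{dlTK95}, and we use a variant of it. We prove all the statements about these objects that we need.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:framework} introduces networks and layerings, and gives a recursive algorithm whose basic form has depth $\tO(m^{1/2})$. Section~\ref{sec:faster} speeds up its main subroutine with the preconditioned interior point method and proves the main theorem. Section~\ref{sec:repair} supplies the repair procedure used by both versions, and Section~\ref{sec:extensions} treats the related problems. The initialization, the preconditioning proof and the discussion of precision are in the appendices.

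\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

\paragraph{Vectors.} Products, quotients, inequalities and scalar functions of vectors are taken entrywise. The indicator vector of a set $S$ is $\one_S$, and $\one$ is the all-ones vector.

\paragraph{Parallel computation.} We work on a PRAM with logarithmic word size. \emph{Depth} is parallel time and \emph{work} is the total number of operations. A task is \emph{in $\NC$} if it can be done deterministically in polylogarithmic depth and polynomial work. We use the standard facts that sorting, transitive closure, following a pointer map for polynomially many steps, and rational arithmetic are in $\NC$~\cite{GHR95}. So is the exact inversion of a nonsingular rational matrix~\cite{Csa76,BCP83}.

\paragraph{Asymptotic notation.} The notation $\tO(\cdot)$ hides factors polylogarithmic in the size of the input.

\subsection{Stable Matching}

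An instance is a simple bipartite graph with $m$ edges and $n$ vertices, called \emph{men} and \emph{women}, or \emph{agents}. Each agent ranks its neighbors strictly, and prefers any neighbor to being unmatched. We discard isolated agents, so $n\le 2m$. A matching is \emph{stable} if there is no edge outside it whose two ends both prefer each other to their current situation. A stable matching always exists~\cite{GS62}. It is \emph{man-optimal} if every man does at least as well in it as in any other stable matching, and \emph{woman-optimal} is defined symmetrically.

\section{Stable Matching by Cycle Layering}\label{sec:framework}

In this section we reduce stable matching to decomposing a digraph into cycles, and we set up the recursion that Section~\ref{sec:faster} will accelerate.

\subsection{Network Formulation}\label{sec:network}

\begin{definition}[Network]
A \emph{network} $G$ is a directed multigraph, with loops allowed, in which the in-degree of every node equals its out-degree and is $1$ or $2$. Nodes of degree $2$ are \emph{gates}. The out-arcs of a gate are labeled \emph{first} and \emph{second}. The only out-arc of any other node is labeled first. We write $A$ for the arc set and $N=|A|$.
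\end{definition}

For $X\subseteq A$, let $\Phi(X)$ consist of the first $i$ out-arcs of every node that is entered by exactly $i$ arcs of $X$. The map $\Phi$ is monotone, and $|\Phi(X)|=|X|$. A set $Z$ is \emph{closed} if $\Phi(Z)=Z$. Equivalently, $Z$ enters each node as often as it leaves it, and it contains the first out-arc of a gate whenever it contains the second. If $Z$ is closed, then $Z$ and $A\setminus Z$ each span a network, with the inherited order on out-arcs. We denote these by $G[Z]$ and $G[A\setminus Z]$.

\paragraph{The network of an instance.} Create a gate for each acceptable pair. An agent $v$ with a list of length $\ell$ gets a \emph{line} of arcs $(v,0),\dots,(v,\ell)$ that passes through the gates of $v$ in order of preference: $(v,i-1)$ enters the $i$-th gate and $(v,i)$ leaves it. At every gate the woman's out-arc is first and the man's is second. We call $(v,0)$ the \emph{start} of the line and $(v,\ell)$ its \emph{end}.

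To close the network, feed the $n$ ends into Batcher's sorting network~\cite{Bat68}, which has $O(n\log^2 n)$ comparators and can be constructed in $\NC$. Each comparator is a gate whose first out-arc carries the larger value. We sort in decreasing order, and identify the outputs with the starts of the lines, listing the men before the women. The resulting network has $N=\tO(m)$ arcs. A closed set is \emph{admissible} if it contains the start of every man and of no woman.

\begin{lemma}\label{lem:reduction}
Stable matchings are in bijection with admissible closed sets. Under this bijection, for a man $u$ and a woman $w$,
\begin{equation}\label{eq:dictionary}
\begin{aligned}
(u,i)\in Z &\iff u \text{ is not matched to one of his top $i$ choices},\\
(w,i)\in Z &\iff w \text{ is matched to one of her top $i$ choices}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ be admissible. Call a pair \emph{matched} if, at its gate, the man's in-arc is in $Z$ and the woman's is not. At such a gate only the first out-arc is in $Z$, so the man's line leaves $Z$ and the woman's line enters it. In each of the other three cases, neither line changes its membership in $Z$. Hence each agent is in at most one matched pair, and \eqref{eq:dictionary} holds. For a pair that is not matched, the man's in-arc is outside $Z$ or the woman's is inside, so one of the two has a better partner. The matching is therefore stable. It determines $Z$, since \eqref{eq:dictionary} fixes the lines and the sorting network is acyclic.

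Conversely, given a stable matching, define $Z$ on the lines by \eqref{eq:dictionary}. By stability, a pair belongs to the matching exactly when the man's in-arc is in $Z$ and the woman's is not. The same case analysis shows that $Z$ obeys the rule $\Phi$ at the gate of every pair. The ends in $Z$ are those of the unmatched men and of the matched women, so their number equals the number of men. When we extend $Z$ through the sorting network, the outputs in $Z$ are thus exactly the starts of the men.
\end{proof}

\subsection{Layerings}

\begin{definition}[Layering]
A \emph{layering} of $G$ is an ordered partition of $A$ into simple directed cycles such that, at every gate, the first out-arc lies on an earlier cycle than the second. These two cycles are the \emph{lower} and the \emph{upper} cycle of the gate. We write $\preceq$ for the partial order generated by placing the lower cycle of each gate below its upper cycle.
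\end{definition}

\begin{lemma}\label{lem:layering}
Every network has a layering. Given a layering, the closed sets are exactly the unions of the down-sets of $\preceq$.
\end{lemma}

\begin{proof}
Following first out-arcs leads to a simple cycle $C$, which is closed. By induction $G[A\setminus C]$ has a layering, and we put $C$ in front of it.

Now fix a layering with earliest cycle $C$, and let $Z$ be closed. The cycle $C$ consists of first out-arcs. If $Z$ contains an arc of $C$, it contains the next one as well, and so $C\subseteq Z$. Otherwise $Z$ contains no arc at any node of $C$. In both cases $Z\setminus C$ is closed in $G[A\setminus C]$. By induction, $Z$ is a union of cycles. Finally, a union of cycles enters each node as often as it leaves it. It is thus closed if and only if it contains the lower cycle of a gate whenever it contains the upper one.
\end{proof}

By Lemmas~\ref{lem:reduction} and~\ref{lem:layering}, it suffices to compute a layering. To do so we will temporarily modify the network. An \emph{exchange} swaps the heads of two arcs. It keeps all degrees and all labels of out-arcs, so its result is again a network. The following lemma is proved in Section~\ref{sec:repair}.

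\begin{lemma}[Repair lemma]\label{lem:repair}
Let $G'$ be obtained from $G$ by one exchange. Given a layering of $G$, we can compute a layering of $G'$ in $\NC$.
\end{lemma}

\subsection{Splitting the Network}

If $Z$ is closed, then a layering of $G[Z]$ followed by a layering of $G[A\setminus Z]$ is a layering of $G$. We would like to find a closed set that contains a constant fraction of the arcs. Such a set need not exist, but we can create one with a few exchanges.

For $S\subseteq A$, the \emph{token process} started at $S$ is the increasing sequence
\[
R_0(S)=S,\qquad R_{j+1}(S)=S\cup\Phi(R_j(S)).
\]
One may picture a token on each arc of $S$. In every round, each token advances along the first unused out-arc of the node it has reached, and it disappears if that arc is in $S$. When $S$ consists of the starts of the men, the motion along the lines is deferred acceptance.

\begin{lemma}[Splitting lemma]\label{lem:split}
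Let $1\le h\le N/3-1$. Order the arcs arbitrarily, and let $S$ be the shortest prefix for which $R=R_h(S)$ has at least $N/3$ arcs. Then $Z=\Phi(R)$ satisfies $N/3\le|Z|\le 2N/3$. Given $R$, we can find in $\NC$ at most $N/h$ exchanges that make $Z$ closed.
\end{lemma}

\begin{proof}
Such a prefix exists and is nonempty, as $R_h(\emptyset)=\emptyset$ and $R_h(A)=A$. Let $S^-$ be the preceding prefix. We have $R_j(S^-)\subseteq R_j(S)$ for all $j$. Since $\Phi$ is monotone and preserves cardinality, the size of the difference is $1$ for $j=0$ and grows by at most $1$ in each round. Hence $|Z|=|R|<N/3+h+1\le 2N/3$.

Write $R_j=R_j(S)$ and $R_{-1}=\emptyset$. We have $R_{j+1}\setminus R_j\subseteq\Phi(R_j)\setminus\Phi(R_{j-1})$, so the sizes $|R_j\setminus R_{j-1}|$ do not increase with $j$. They sum to at most $N$, and therefore
\[
|R\setminus Z|=|Z\setminus R|\le|R_{h+1}\setminus R_h|\le N/h.
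\]
Pair the arcs of $Z\setminus R$ with those of $R\setminus Z$, and exchange the heads in each pair. Afterwards, $Z$ enters each node exactly as often as $R$ did before. Its image under the new map $\Phi$ is thus the old $\Phi(R)$, which is $Z$.
\end{proof}

\subsection{The Basic Algorithm}

The recursion is shown in Figure~\ref{fig:layer}. Its correctness follows from Lemmas~\ref{lem:repair} and~\ref{lem:split}, since undoing an exchange is itself an exchange.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.96\textwidth}
\vspace{4pt}
$\textsc{Layer}(G)$, with a parameter $h=h(N)$
\begin{enumerate}
\item If $N<100$, return the layering constructed in Lemma~\ref{lem:layering}.
\item For all prefixes $S$ of $A$ in parallel, compute $R_h(S)$.
\item Apply Lemma~\ref{lem:split}, obtaining a network $G'$ and a closed set $Z$ of $G'$.
\item In parallel, call $\textsc{Layer}(G'[Z])$ and $\textsc{Layer}(G'[A\setminus Z])$. Concatenate the results.
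\item Undo the exchanges of line 3 one at a time, updating the layering by Lemma~\ref{lem:repair}.
\end{enumerate}
\vspace{2pt}
\end{minipage}}
\caption{Computing a layering}\label{fig:layer}
\end{figure}

Suppose that $R_h(S)$ can be computed in depth $\tau$ and polynomial work. Then the depth $T(N)$ of \textsc{Layer} on networks with at most $N$ arcs satisfies
\begin{equation}\label{eq:recurrence}
T(N)\le T(2N/3)+\tau+\tO(N/h).
\end{equation}
The two recursive calls partition the arcs, so there are $O(N)$ calls in all and the work is polynomial. Running the token process directly gives $\tau=\tO(h)$. With $h=\lceil\sqrt N\rceil$ we obtain depth $\tO(\sqrt m)$, which matches~\cite{FMP00} by combinatorial means.

\section{A Faster Algorithm for Stable Matching}\label{sec:faster}

We now show that $\tau=\tO(\sqrt h)$ is achievable. Throughout this section we fix a network, a set $S$ and an integer $2\le h\le N$.

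\subsection{The Regularized Complementarity Problem}

We place a real potential $y_e$ on each arc $e$. Each gate sends the larger of its two incoming potentials to its first out-arc, and the smaller to its second. The arcs of $S$ are held at potential $1$. Every other arc is also joined to a hub of potential $0$, so that it receives $1-\lambda$ times the value sent to it plus $\lambda$ times the value of the hub. We refer to these connections as the \emph{star}, and to $\lambda\in[1/h,1]$ as its weight.

To write this in matrix form, name the in-arcs of each gate $a$ and $a'$ arbitrarily. Let $P$ be the permutation matrix that moves the entry of $a$ to the first out-arc and the entry of $a'$ to the second. At a node of degree $1$, it moves the entry of the in-arc to the out-arc. Let $E$ be the diagonal matrix that zeroes the entries in $S$, and put
\[
Q=(1-\lambda)EP.
\]
For $\mu\ge0$ define $F_\mu:\R^A\to\R^A$ as follows. At each gate, let $d=(y_a-y_{a'})/2$ and $r=\sqrt{d^2+\mu}$, and set
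\begin{equation}\label{eq:smooth}
F_\mu(y)_a=\frac{y_a+y_{a'}}2+r,\qquad F_\mu(y)_{a'}=\frac{y_a+y_{a'}}2-r.
\end{equation}
Entries of arcs that enter nodes of degree $1$ are unchanged. Thus $F_0$ sorts the two inputs of each gate, and $F_\mu$ is a smoothed version of it. We study the equation
\begin{equation}\label{eq:fixed}
y=QF_\mu(y)+\one_S.
\end{equation}

For $\mu>0$ the Jacobian of $F_\mu$ is a stochastic matrix, because $|d/r|\le1$. Moreover $\inorm{F_\mu(y)-F_0(y)}\le\sqrt\mu$. So $F_\mu$ is nonexpansive in $\ell_\infty$ for all $\mu\ge0$, and the right side of \eqref{eq:fixed} is a contraction with factor $1-\lambda$. It follows that \eqref{eq:fixed} has a unique solution $y(\lambda,\mu)$, and that $\inorm{y(\lambda,\mu)-y(\lambda,0)}\le\sqrt\mu/\lambda$. By the implicit function theorem, the solution is smooth in $(\lambda,\mu)$ for $\mu>0$.

\begin{lemma}\label{lem:times}
Let $t_e=\min\{j: e\in R_j(S)\}$, with $t_e=\infty$ if there is no such $j$. Then $y(\lambda,0)_e=(1-\lambda)^{t_e}$, with the conventions $0^0=1$ and $(1-\lambda)^\infty=0$.
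\end{lemma}

\begin{proof}
If $e\in S$ then $t_e=0$. Otherwise let $e$ be the $i$-th out-arc of its tail. Then $e\in R_{j+1}(S)$ exactly when at least $i$ in-arcs of that node are in $R_j(S)$. So $t_e$ is one more than the $i$-th smallest time of an in-arc, and $(1-\lambda)^{t_e}$ is $1-\lambda$ times the $i$-th largest incoming potential. This is \eqref{eq:fixed} for $\mu=0$.
\end{proof}

For $\lambda=1/h$, potentials remain bounded away from zero for $h$ rounds, so an approximate solution will reveal $R_h(S)$.

\paragraph{Centrality.} At each gate let $x=r-d$ and $s=r+d$. For $\mu>0$ these are the unique positive numbers with $xs=\mu$ and $s=x+y_a-y_{a'}$. Let $B$ be the matrix with one column for each gate, equal to $+1$ at $a$, to $-1$ at $a'$, and to $0$ elsewhere. Then $F_\mu(y)=y+Bx$ and $s=x+B^\top y$. Equation~\eqref{eq:fixed} becomes
\begin{equation}\label{eq:yfromx}
y=(I-Q)^{-1}(QBx+\one_S).
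\end{equation}
Consequently, the vector $x=x(\lambda,\mu)$ satisfies
\begin{equation}\label{eq:central}
Mx+c=\frac\mu x,\qquad\text{where}\quad M=I+B^\top(I-Q)^{-1}QB,\quad c=B^\top(I-Q)^{-1}\one_S.
\end{equation}
This is the central path equation of a linear complementarity problem. We call $x(\lambda,\mu)$ the \emph{central point}.

\begin{lemma}\label{lem:monotone}
For every vector $v$ we have $v^\top Mv\ge0$.
\end{lemma}

\begin{proof}
Let $\phi=(I-Q)^{-1}QBv$ and $\phi'=\phi+Bv$. Then $\phi=Q\phi'$, so $\|\phi\|_2\le\|\phi'\|_2$. Since $B^\top B=2I$,
\[
2v^\top Mv=2\|v\|_2^2+2v^\top B^\top\phi=\|\phi'\|_2^2-\|\phi\|_2^2\ge0.\qedhere
\]
\end{proof}

\subsection{Bounding Congestion}

The usual analysis of \eqref{eq:central} bounds the relative change of $x$ in $\ell_2$ norm, and leads to $\tO(\sqrt N)$ steps. The star gives a much better bound in $\ell_\infty$ norm. Set
\[
K=2+\Big\lceil\sqrt{2h\lceil\log_2(2N)\rceil}\Big\rceil=\tO(\sqrt h).
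\]

\begin{lemma}[Preconditioning lemma]\label{lem:precond}
For all $\lambda\in[1/h,1]$ and $\mu>0$,
\[
\inorm{\mu\,\frac{\partial y}{\partial\mu}}\le\frac{K-2}{2}\sqrt\mu.
\]
\end{lemma}

The proof is in Appendix~\ref{sec:precondproof}. The idea is that passing through a gate adds at most $\mu/4$ to the square of the relevant quantity, while the star limits the memory of the network to about $h$ gates.

\begin{corollary}\label{cor:congestion}
For all $\lambda\in[1/h,1]$ and $0<\mu\le1$:
\begin{enumerate}
\item $\inorm{\mu\,\partial(\ln x)/\partial\mu}\le K$;
\item $\inorm{y(\lambda,\mu)-y(\lambda,0)}\le(K-2)\sqrt\mu$, and in particular $\inorm{y(\lambda,\mu)}\le K-1$;
\item every entry of $x$ lies in $[\mu/(2K),\,2K]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let a dot denote $\mu\,\partial/\partial\mu$. At a gate, $\dot r=(d\dot d+\mu/2)/r$, so $\dot x=(\mu/2-x\dot d)/r$. Using $\mu/x=s\le2r$ and $r\ge\sqrt\mu$, we get
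\[
\left|\frac{\dot x}x\right|=\frac{|s/2-\dot d|}r\le1+\frac{\inorm{\dot y}}{\sqrt\mu}\le K.
\]
For the second claim, integrate Lemma~\ref{lem:precond} from $0$ to $\mu$, and recall that $y(\lambda,0)\in[0,1]^A$. It follows that $|d|\le K-1$ and $r\le K$. Hence $x,s\le2K$, and $x=\mu/s\ge\mu/(2K)$.
\end{proof}

\subsection{Executing the Interior Point Method}

By Corollary~\ref{cor:congestion}, we can change $\mu$ by a factor of $1-\Theta(1/K)$ while changing each entry of the central point only slightly. The new central point may still be far away in $\ell_2$ norm, so the usual convergence guarantee for Newton's method does not apply. Following~\cite{LS20,AMV20}, we instead modify the equation outside a box that is known to contain its solution.

\begin{lemma}[Progress lemma]\label{lem:progress}
Let $\lambda\in[1/h,1]$, $\mu\in[N^{-O(1)},1]$ and $\bar x>0$ be rational, and suppose that $\inorm{x(\lambda,\mu)/\bar x-\one}\le1/10$. Then we can compute $x(\lambda,\mu)$ in $\NC$ to any prescribed entrywise relative error $N^{-O(1)}$.
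\end{lemma}

\begin{proof}
Write $x(\lambda,\mu)=\bar x(\one+\rho^*)$. Let $D$ be the diagonal matrix with diagonal $\bar x$, and put
\[
\widetilde M=\frac{DMD}\mu,\qquad b=\one-\frac{D(M\bar x+c)}\mu,\qquad\psi(t)=\frac{t^2}{1+t}.
\]
Multiply \eqref{eq:central} by $D/\mu$ and use $1/(1+t)=1-t+\psi(t)$. This gives
\[
(I+\widetilde M)\rho^*=b+\psi(\rho^*).
\]
Let $\widetilde\psi$ agree with $\psi$ on $[-1/10,1/10]$ and be continued as a constant on either side. On this interval $|\psi'(t)|=|1-(1+t)^{-2}|\le1/4$, so $\widetilde\psi$ is $1/4$-Lipschitz. By Lemma~\ref{lem:monotone}, $v^\top(I+\widetilde M)v\ge\|v\|_2^2$ for all $v$. Thus $I+\widetilde M$ is invertible, and its inverse has spectral norm at most $1$. The map
\begin{equation}\label{eq:iteration}
\rho\longmapsto(I+\widetilde M)^{-1}\big(b+\widetilde\psi(\rho)\big)
\end{equation}
is therefore a contraction in $\ell_2$ with factor $1/4$. Its fixed point is $\rho^*$, because $\inorm{\rho^*}\le1/10$. Starting from $\rho=0$, the initial error is at most $\sqrt N$, and $O(\log N)$ iterations suffice. Forming $M$ and inverting $I+\widetilde M$ are in $\NC$. The rounding of the iterates is discussed in Appendix~\ref{sec:precision}.
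\end{proof}

\begin{lemma}[Simulation lemma]\label{lem:simulate}
We can compute $R_h(S)$ deterministically in $\tO(\sqrt h)$ depth and polynomial work.
\end{lemma}

\begin{proof}
In Appendix~\ref{sec:init} we show how to compute, within these bounds, a vector $\bar x$ with
\begin{equation}\label{eq:invariant}
\inorm{\ln\big(x(\lambda,\mu)/\bar x\big)}\le1/50
\end{equation}
for $\lambda=1/h$ and $\mu=1$. We keep $\lambda=1/h$, and lower $\mu$ to $\mu_{\min}=(20hK)^{-2}$ while maintaining \eqref{eq:invariant}.

In each step we multiply $\mu$ by a factor between $1-\frac1{50K}$ and $1-\frac1{100K}$, except that the last step may be shorter. This changes $\ln\mu$ by at most $1/(49K)$. By Corollary~\ref{cor:congestion}, it changes each entry of $\ln x$ by at most $1/49$. Since $e^{1/49+1/50}<1.1$, Lemma~\ref{lem:progress} applies and restores \eqref{eq:invariant}. There are $O(K\log N)=\tO(\sqrt h)$ steps.

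In the last step we compute $x$ to relative error $1/(40Kh^2)$, and hence to absolute error $1/(20h^2)$. We then evaluate \eqref{eq:yfromx}. As a map on $\ell_\infty$, the matrix $(I-Q)^{-1}QB$ has norm at most $h$. So we obtain $y(\lambda,\mu_{\min})$ to within $1/(20h)$. By Corollary~\ref{cor:congestion}, we have then obtained $y(\lambda,0)$ to within $1/(10h)$.

By Lemma~\ref{lem:times}, the potential $y(\lambda,0)_e$ is at least $(1-1/h)^h$ if $e\in R_h(S)$, and at most $(1-1/h)^{h+1}$ otherwise. These two numbers differ by at least $1/(4h)$. Comparing our estimate with their midpoint thus decides whether $e\in R_h(S)$.
\end{proof}

\subsection{Wrapping Up}

We run \textsc{Layer} with $h=\lceil N^{2/3}\rceil$, which satisfies $2\le h\le N/3-1$ for $N\ge100$. By Lemma~\ref{lem:simulate}, the recurrence \eqref{eq:recurrence} becomes $T(N)\le T(2N/3)+\tO(N^{1/3})$. We have proved the following.

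\begin{lemma}\label{lem:layerfast}
A layering of a network with $N$ arcs can be computed deterministically in $\tO(N^{1/3})$ depth and polynomial work.
\end{lemma}

\begin{theorem}\label{thm:main}
Given a stable matching instance with $m$ acceptable pairs, we can compute the man-optimal and the woman-optimal stable matching deterministically in $\tO(m^{1/3})$ depth and polynomial work. Within the same bounds, we obtain a partially ordered set of size $\tO(m)$ whose down-sets are in explicit bijection with all the stable matchings.
\end{theorem}

\begin{proof}
Build the network of Section~\ref{sec:network}, layer it by Lemma~\ref{lem:layerfast}, and compute $\preceq$ by transitive closure. Let $\mathcal I_0$ be the smallest down-set that covers the starts of all men. Let $\mathcal I_1$ be the largest down-set that covers no start of a woman. By Lemmas~\ref{lem:reduction} and~\ref{lem:layering}, stable matchings correspond to the down-sets $\mathcal I$ with $\mathcal I_0\subseteq\mathcal I\subseteq\mathcal I_1$. Since a stable matching exists, $\mathcal I_0\subseteq\mathcal I_1$. By \eqref{eq:dictionary}, the set $\mathcal I_0$ gives each man his best stable partner, and $\mathcal I_1$ does the same for each woman. The required partially ordered set is $\mathcal I_1\setminus\mathcal I_0$.
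\end{proof}

\section{Repairing the Layering}\label{sec:repair}

It remains to prove Lemma~\ref{lem:repair}. An exchange can alter many cycles of a layering. We therefore pass to a more flexible object, on which an exchange has a simple effect.

\begin{definition}[Timetable]
A sequence of distinct arcs is \emph{ordered} if the second out-arc of a gate appears in it only after the first out-arc of that gate. A \emph{timetable} is an ordered sequence of all the arcs, presented as a concatenation of closed walks.
\end{definition}

\paragraph{From timetables to layerings.}

\begin{lemma}\label{lem:erase}
Given a timetable, we can compute a layering in $\NC$.
\end{lemma}

\begin{proof}
We first describe a sequential procedure. Scan the arcs in order, and maintain a simple path from the initial node of the current closed walk to the current node. Append each new arc to the path. If its head was already on the path, remove the simple cycle that has just been formed. The path is empty at the end of each closed walk, so the removed cycles partition $A$.

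Consider the moment just before the second out-arc of a gate is scanned. The path is simple and ends at this gate, so it contains no arc leaving the gate. The first out-arc has been scanned already, and hence it has been removed. So the cycles, in order of removal, form a layering.

To parallelize this, observe that every arc on the path is the most recently scanned out-arc of its tail. Indeed, the walk cannot leave that tail again without returning to it, and returning removes the arc. The path at time $j$ can thus be found by starting at the initial node of the current walk and following the most recently scanned out-arcs until the current node is met. We do this for all $j$ in parallel. Comparing consecutive paths yields the cycles.
\end{proof}

\paragraph{From layerings to walks.} In the other direction, we need a walk that ends at a prescribed arc.

\begin{lemma}\label{lem:tour}
Given a layering and an arc $p$, we can compute in $\NC$ an ordered closed walk that starts at the head of $p$, ends with $p$, and whose arc set is closed.
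\end{lemma}

\begin{proof}
Again we begin with a sequential description. Initially all cycles are unmarked.
\begin{quote}
$\textsc{Tour}(e)$: Mark the cycle that contains $e$. Write down its arcs in order, starting at the head of $e$ and ending with $e$. Just before writing the second out-arc of a gate, check whether the lower cycle of that gate is unmarked. If it is, call \textsc{Tour} on the arc by which the lower cycle enters the gate.
\end{quote}
Each call writes a closed walk, and we claim that the walk written by $\textsc{Tour}(p)$ is the one we want. Call a cycle \emph{finished} once its call has returned. The marked, unfinished cycles form a chain that decreases in $\preceq$ and ends at the current cycle. So when a second out-arc is written, the lower cycle of its gate is finished. This shows that the walk is ordered, and that the finished cycles always form a down-set. By Lemma~\ref{lem:layering}, the arc set of the walk is closed. It consists of the cycles $C\preceq C_0$, where $C_0$ is the cycle of $p$.

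We now determine, for each $C\prec C_0$ in parallel, the arc of $C$ on which \textsc{Tour} is called. For an arc $e$ on a cycle $C'\succ C$, go around $C'$ starting at the head of $e$, that node included. Stop at the first gate whose upper cycle is $C'$ and whose lower cycle $C''$ satisfies $C''\succeq C$. Such a gate exists by the definition of $\preceq$. Let $f_C(e)$ be the arc by which $C''$ enters this gate.

Suppose that $\textsc{Tour}(e)$ is called while $C$ is unmarked. The calls it makes before reaching this gate are on cycles that are not $\succeq C$, so $C$ is still unmarked at the gate. The cycle $C''$ cannot be finished, because $C$ is not. It cannot be marked and unfinished either, because $C''\prec C'$. So $\textsc{Tour}(f_C(e))$ is called, and $C$ is unmarked at that time. By induction, the arc we seek is the first arc of $C$ in the sequence $p,f_C(p),f_C(f_C(p)),\dots$. Once $\preceq$ is known, we can tabulate $f_C$ and follow this sequence in $\NC$.

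We now know the gates at which recursive calls are made. At such a gate, the walk passes from the in-arc of the upper cycle to the first out-arc, and later from the in-arc of the lower cycle to the second out-arc. At every other node it stays on its current cycle. Regarding the walk as cyclic, this gives the successor of each of its arcs. We list the walk by following successors from $p$.
\end{proof}

\paragraph{Performing an exchange.}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Let $p\neq q$ be the arcs whose heads are swapped, and let $z_p$ and $z_q$ be their heads in $G$. Let $W_p$ be the walk that Lemma~\ref{lem:tour} gives for $p$ in $G$. The cycles that it does not cover form a layering of the remaining network. We distinguish two cases.

Suppose first that $q$ lies on $W_p$. Write $W_p=W_1W_2$, where $W_1$ ends with $q$ and $W_2$ ends with $p$. The walk $W_1$ starts at $z_p$, and $W_2$ starts at $z_q$. In $G'$ the head of $q$ is $z_p$ and the head of $p$ is $z_q$. So $W_1$ and $W_2$ are both closed walks of $G'$.

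Suppose instead that $q$ does not lie on $W_p$. Apply Lemma~\ref{lem:tour} to $q$ in the remaining network, obtaining $W_q$. In $G'$, the walk $W_p$ leads from $z_p$ to $z_q$, and $W_q$ leads from $z_q$ to $z_p$. So $W_pW_q$ is a closed walk of $G'$.

In both cases, append the cycles that are still uncovered, in their original order. They contain neither $p$ nor $q$, so they are cycles of $G'$ too. The resulting sequence is ordered in $G$, since each part is ordered in the network left by the earlier parts. An exchange does not affect the labels of out-arcs, so the sequence is a timetable of $G'$. Lemma~\ref{lem:erase} turns it into a layering.
\end{proof}

\section{Extending the Algorithm to Related Problems}\label{sec:extensions}

\paragraph{Non-bipartite instances.} In the \emph{stable roommates} problem the graph of acceptable pairs need not be bipartite, and a stable matching may fail to exist. The \emph{lexicographically first maximal matching} of a graph with ordered edges is obtained by scanning the edges and taking each one whose ends are both free.

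\begin{corollary}
On simple graphs with $m$ edges, we can do each of the following deterministically in $\tO(m^{1/3})$ depth and polynomial work: solve stable roommates or report that there is no solution, and compute the lexicographically first maximal matching.
\end{corollary}

\begin{proof}
Replace each agent $v$ by a man $v'$ and a woman $v''$ who both inherit the list of $v$. Each edge $\{u,v\}$ becomes the two edges $\{u',v''\}$ and $\{v',u''\}$. Stable matchings of the original instance correspond to stable matchings of the new one that are symmetric under swapping the two copies. By \eqref{eq:dictionary}, symmetry means that for all $v$ and $i$, exactly one of $(v',i)$ and $(v'',i)$ lies in $Z$.

Compute a layering, and introduce a Boolean variable for each cycle. The conditions that $Z$ be closed, admissible and symmetric are all clauses with at most two literals. We can find a satisfying assignment, or decide that there is none, in $\NC$~\cite{CL88}.

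For the second claim, let each vertex rank its neighbors according to the order of the edges. The ends of the earliest edge are each other's first choice, so every stable matching contains this edge. Deleting them and repeating shows that the lexicographically first maximal matching is the unique stable matching.
\end{proof}

\paragraph{Comparator circuits.} A comparator circuit is an acyclic Boolean circuit in which each gate maps $(a,b)$ to $(a\vee b,\,a\wedge b)$ and each wire is read at most once. Its depth is the largest number of gates on a path.

\begin{corollary}
A comparator circuit with $m$ gates and depth $h$ can be evaluated deterministically in $\tO(\min\{m^{1/3},h^{1/2}\})$ depth and polynomial work.
\end{corollary}

\begin{proof}
Discard the wires that meet no gate, label the $\vee$ output of each gate as first, and let $S$ be the set of inputs equal to $1$. For the first bound, close the circuit with a sorting network as in Section~\ref{sec:network}, listing the inputs in $S$ first. Gates preserve the number of ones, so the wires of value $1$ extend to a closed set whose inputs are exactly $S$. By acyclicity it is the only such closed set. It is therefore the smallest closed set containing $S$, which we can read off from a layering.

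For the second bound, assume $h\ge2$, and connect each output to a different input through a path of $h+1$ new arcs. No token returns to an input within $h$ rounds. By induction on depth, a wire has value $1$ exactly when it lies in $R_h(S)$. Now apply Lemma~\ref{lem:simulate}.
\end{proof}

\appendix

\section{Initializing the Interior Point Method}\label{sec:init}

We need to establish \eqref{eq:invariant} for $\lambda=1/h$ and $\mu=1$. When $\lambda=1$ we have $Q=0$ and $y=\one_S$. The central point is then given explicitly by $x=\sqrt{d^2+1}-d$ with $d\in\{0,\pm1/2\}$. We start there and gradually weaken the star.

\begin{lemma}\label{lem:init}
For $\mu=1$ and $\lambda\in[1/h,1]$ we have $\inorm{\lambda\,\partial(\ln x)/\partial\lambda}\le K$.
\end{lemma}

\begin{proof}
Let a dot denote $\lambda\,\partial/\partial\lambda$, and let $J$ be the Jacobian of $F_1$ at $y$. Differentiating \eqref{eq:fixed} gives
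\[
\dot y=QJ\dot y-\lambda EPF_1(y).
\]
Since $J$ is stochastic, $\inorm{\dot y}\le(1-\lambda)\inorm{\dot y}+\lambda\inorm{F_1(y)}$. By Corollary~\ref{cor:congestion},
\[
\inorm{\dot y}\le\inorm{F_1(y)}\le\inorm y+1\le K.
\]
At each gate $\dot x=(d/r-1)\dot d=-x\dot d/r$, and $r\ge1$. Hence $|\dot x/x|\le|\dot d|\le K$.
\end{proof}

We lower $\lambda$ from $1$ to $1/h$ with the same step sizes as in the proof of Lemma~\ref{lem:simulate}. By Lemma~\ref{lem:init}, each step changes each entry of $\ln x$ by at most $1/49$. Lemma~\ref{lem:progress} then restores \eqref{eq:invariant}. This takes $O(K\log h)=\tO(\sqrt h)$ steps.

\section{Preconditioning Proof}\label{sec:precondproof}

\begin{proof}[Proof of Lemma~\ref{lem:precond}]
Let a dot denote $\mu\,\partial/\partial\mu$, taken along the solution of \eqref{eq:fixed}. Put $z=F_\mu(y)$, and define $\phi=\dot y/\sqrt\mu$ and $\phi'=\dot z/\sqrt\mu$. Then $\phi=Q\phi'$. For $\kappa>0$ we use the potential
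\[
\Gamma(v)=\frac1N\sum_{e\in A}\cosh(\kappa v_e).
\]
We show that the gates increase $\Gamma$ only slightly, and that the star contracts it.

\paragraph{The gates.} By \eqref{eq:smooth}, at each gate the pairs $(\phi_a,\phi_{a'})$ and $(\phi'_a,\phi'_{a'})$ have the same mean $\sigma$. Their half-differences are $\delta=\dot d/\sqrt\mu$ and $\delta'=\dot r/\sqrt\mu$. The Cauchy--Schwarz inequality gives
\[
\dot r^{\,2}=\frac{\big(d\cdot\dot d+\sqrt\mu\cdot\sqrt\mu/2\big)^2}{d^2+\mu}\le\dot d^{\,2}+\frac\mu4,
\]
so $\delta'^2\le\delta^2+1/4$. For $t>0$, the derivative of $t\mapsto\ln\cosh(\kappa\sqrt t)$ is $\kappa\tanh(\kappa\sqrt t)/(2\sqrt t)$, which lies in $[0,\kappa^2/2]$. Therefore $\cosh(\kappa\delta')\le e^{\kappa^2/8}\cosh(\kappa\delta)$, and
\[
\cosh(\kappa\phi'_a)+\cosh(\kappa\phi'_{a'})=2\cosh(\kappa\sigma)\cosh(\kappa\delta')\le e^{\kappa^2/8}\big(\cosh(\kappa\phi_a)+\cosh(\kappa\phi_{a'})\big).
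\]
On arcs that enter nodes of degree $1$, we have $\phi'=\phi$. Summing over all nodes,
\begin{equation}\label{eq:gates}
\Gamma(\phi')\le e^{\kappa^2/8}\,\Gamma(\phi).
\end{equation}

\paragraph{The star.} The vector $\phi=Q\phi'$ is obtained from $\phi'$ by permuting the entries, setting some of them to zero, and multiplying by $1-\lambda$. The function $\ln\cosh$ is convex and vanishes at $0$, so $\cosh((1-\lambda)t)\le\cosh(t)^{1-\lambda}$. By concavity of $t\mapsto t^{1-\lambda}$,
\begin{equation}\label{eq:star}
\Gamma(\phi)\le\frac1N\sum_{e\in A}\cosh(\kappa\phi'_e)^{1-\lambda}\le\Gamma(\phi')^{1-\lambda}.
\end{equation}

\paragraph{Conclusion.} Combining \eqref{eq:gates} and \eqref{eq:star} gives $\lambda\ln\Gamma(\phi)\le\kappa^2/8$, and hence $\ln\Gamma(\phi)\le\kappa^2h/8$. On the other hand, $\Gamma(\phi)\ge e^{\kappa\inorm\phi}/(2N)$. Thus
\[
\inorm\phi\le\frac{\ln(2N)}\kappa+\frac{\kappa h}8.
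\]
Choosing $\kappa=\sqrt{8\ln(2N)/h}$, we get $\inorm\phi\le\frac12\sqrt{2h\ln(2N)}\le(K-2)/2$.
\end{proof}

\section{Discussion on Numerical Precision}\label{sec:precision}

The parameters $\lambda$ and $\mu$ stay in $[N^{-O(1)},1]$, and each step may use any factor from an interval of length $1/(100K)$. So their whole schedule can be chosen among rationals with $O(\log N)$ bits. By Corollary~\ref{cor:congestion}, the entries of every central point that we visit lie in $[N^{-O(1)},N^{O(1)}]$. We can therefore round $\bar x$ to $O(\log N)$ bits after each step, at the cost of an inverse polynomial relative error.

Within a step, $M$, $b$ and $(I+\widetilde M)^{-1}$ are computed exactly, and their entries have polynomial length. After each application of \eqref{eq:iteration}, we round the entries of $\rho$ to integer multiples of some $\eta=N^{-O(1)}$. As the map contracts by a factor of $1/4$, the $\ell_2$ error after $j$ iterations is at most $4^{-j}\sqrt N+\frac43\eta\sqrt N$. This is as small as Lemma~\ref{lem:progress} requires for a suitable $\eta$ and $j=O(\log N)$. Errors do not accumulate from one step to the next, because each step converges to the exact central point for its own parameters.

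\begin{thebibliography}{99}

\bibitem{ABPS26} V.~Ashvinkumar, A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: Near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.

\bibitem{AMV20} K.~Axiotis, A.~M\k{a}dry, and A.~Vladu. Circulation control for faster minimum cost flow in unit-capacity graphs. In \emph{FOCS}, 2020.

\bibitem{Bat68} K.~E. Batcher. Sorting networks and their applications. In \emph{AFIPS Spring Joint Computer Conference}, 1968.

\bibitem{BCP83} A.~Borodin, S.~Cook, and N.~Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. \emph{Information and Control}, 58, 1983.

\bibitem{CMSV17} M.~B. Cohen, A.~M\k{a}dry, P.~Sankowski, and A.~Vladu. Negative-weight shortest paths and unit capacity minimum cost flow in $\tO(m^{10/7}\log W)$ time. In \emph{SODA}, 2017.

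\bibitem{CFL14} S.~A. Cook, Y.~Filmus, and D.~T.~M. L\^e. The complexity of the comparator circuit value problem. \emph{ACM Transactions on Computation Theory}, 6(4), 2014.

\bibitem{CL88} S.~A. Cook and M.~Luby. A simple parallel algorithm for finding a satisfying truth assignment to a 2-CNF formula. \emph{Information Processing Letters}, 27, 1988.

\bibitem{Csa76} L.~Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM Journal on Computing}, 5(4), 1976.

\bibitem{dlTK95} P.~de~la Torre and C.~P. Kruskal. Fast parallel algorithms for all-sources lexicographic search and path-algebra problems. \emph{Journal of Algorithms}, 19, 1995.

\bibitem{Fed92} T.~Feder. A new fixed point approach for stable networks and stable marriages. \emph{Journal of Computer and System Sciences}, 45, 1992.

\bibitem{FMP00} T.~Feder, N.~Megiddo, and S.~A. Plotkin. A sublinear parallel algorithm for stable matching. \emph{Theoretical Computer Science}, 233, 2000. Preliminary version in \emph{SODA}, 1994.

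\bibitem{FKPS10} P.~Flor\'een, P.~Kaski, V.~Polishchuk, and J.~Suomela. Almost stable matchings by truncating the Gale--Shapley algorithm. \emph{Algorithmica}, 58, 2010.

\bibitem{GS62} D.~Gale and L.~S. Shapley. College admissions and the stability of marriage. \emph{American Mathematical Monthly}, 69, 1962.

\bibitem{GHR95} R.~Greenlaw, H.~J. Hoover, and W.~L. Ruzzo. \emph{Limits to Parallel Computation: P-Completeness Theory}. Oxford University Press, 1995.

\bibitem{GI89} D.~Gusfield and R.~W. Irving. \emph{The Stable Marriage Problem: Structure and Algorithms}. MIT Press, 1989.

\bibitem{HLMT26} G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

\bibitem{IL86} R.~W. Irving and P.~Leather. The complexity of counting stable marriages. \emph{SIAM Journal on Computing}, 15(3), 1986.

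\bibitem{LS20} Y.~P. Liu and A.~Sidford. Faster divergence maximization for faster maximum flow. arXiv:2003.08929, 2020.

\bibitem{Mad13} A.~M\k{a}dry. Navigating central path with electrical flows: From flows to matchings, and back. In \emph{FOCS}, 2013.

\bibitem{MS92} E.~W. Mayr and A.~Subramanian. The complexity of circuit value and network stability. \emph{Journal of Computer and System Sciences}, 44, 1992.

\bibitem{Sub94} A.~Subramanian. A new approach to stable matching problems. \emph{SIAM Journal on Computing}, 23(4), 1994.

\bibitem{Vla25} A.~Vladu. Breaking the barrier of self-concordant barriers: Faster interior point methods for M-matrices. In \emph{STOC}, 2025.

\bibitem{Wil96} D.~B. Wilson. Generating random spanning trees more quickly than the cover time. In \emph{STOC}, 1996.

\end{thebibliography}

\end{document}
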